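\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{assM}{Assumption M}
\newtheorem{remark}{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\Ex}{\mathbf E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\sR}{\mathsf R}
\renewcommand{\hat}{\widehat}

\title{Optimal sparsity oracle inequalities in deviation\\ for arbitrary dictionaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study regression with random design under the single assumption $\Ex[Y^2|X]\le m^2$. For any dictionary of $M$ functions, we construct an estimator that, with probability $1-\delta$, predicts as well as every $s$-sparse linear combination up to a remainder of order $m^2\{s\log(eM/s)+\log(1/\delta)\}/n$. The leading constant is one and the rate is optimal. For linear regression in dimension $d$, this removes the factor $\log(n/d)$ from the best known distribution-free bound. The estimator needs to know either $m$ or $\delta$, and one of the two is necessary. Versions for density estimation and classification are also given.

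\medskip\noindent\emph{Keywords:} aggregation of estimators; heavy tails; oracle inequalities; random design; sparsity.
\end{abstract}

\section{Introduction}

Prediction from a large dictionary is possible without the conditions on the Gram matrix that are used to analyze the Lasso. For Gaussian regression with fixed design, Rigollet and Tsybakov \cite{RT} showed that one can mimic the best $s$-sparse combination of $M$ functions at the optimal price $s\log(eM/s)/n$. For i.i.d.\ data, Dalalyan and Tsybakov \cite{DT} proved a sparsity oracle inequality (SOI) with leading constant one for mirror averaging. In regression with a normalized dictionary, their bound reads
\begin{equation}\label{DT}
\Ex\|\hat f-f\|^2\le \|f_\lambda-f\|^2+\frac{4\beta}{n+1}\sum_{j=1}^M\log\Bigl(1+\frac{|\lambda_j|}{\tau}\Bigr)+4\tau^2M+\frac{\beta}{n+1}.
\end{equation}
It requires a uniformly bounded dictionary, an exponential moment of the noise, and $\|\lambda\|_1\le R-2M\tau$ for a radius $R$ fixed in advance. The temperature $\beta$ grows like $R^2$, and each nonzero coefficient costs a factor $\log(nM)$.

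Several of these restrictions have since been relaxed. Gerchinovitz \cite{Ger} dispensed with $R$, and Qian, Rakhlin and Zhivotovskiy \cite{QRZ} removed all dependence on the size of $\lambda$ for bounded responses. These risk bounds hold in expectation and contain $\log n$. Bounds in deviation are available under boundedness assumptions, see \cite{AL,LR}.

For an arbitrary design, the optimal bound in deviation has been unknown even for one linear space of dimension $d$. The estimator of Forster and Warmuth \cite{FW} has expected excess risk of order $m^2d/n$, but Mourtada, Va\v{s}kevi\v{c}ius and Zhivotovskiy \cite{MVZ} showed that it can fail with constant probability. They constructed an estimator, depending on both $m$ and $\delta$, whose excess risk is at most
\begin{equation}\label{MVZ}
Cm^2\,\frac{d\log(n/d)+\log(1/\delta)}{n}
\end{equation}
with probability $1-\delta$. The recent paper \cite{TLSJ} still reports \eqref{MVZ} as the best known guarantee.

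The aim of this paper is to obtain the optimal bound in deviation with no assumption on the design, the dictionary or the coefficients. We prove an oracle inequality with leading constant one for any countable family of linear spaces. For a single space it gives \eqref{MVZ} without the factor $\log(n/d)$. For the spaces spanned by subsets of a dictionary it gives the optimal SOI. The main new ingredient is a local entropy bound for truncated linear functions that holds for every distribution and contains no logarithm of the radius.

Section~\ref{s2} fixes the notation. Section~\ref{s3} defines the estimators and states the two main theorems. The SOI and its optimality are the subject of Section~\ref{s4}. Density estimation and classification are treated in Section~\ref{s5}, and Section~\ref{s6} discusses related methods and what remains open. The longer proofs are in the Appendix.

\section{Notation and assumptions}\label{s2}

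Let $(X_1,Y_1),\dots,(X_n,Y_n)$ be independent copies of $(X,Y)\in\mathcal X\times\RR$. We denote their law by $P$, their empirical measure by $P_n$, and the law of $X$ by $P_X$. We write $Qg=\int g\,dQ$, $\|g\|_Q^2=Qg^2$ and $\|g\|=\|g\|_{P_X}$, which may be infinite. The regression function is $f(x)=\Ex[Y|X=x]$.

\begin{assM}
There is $m>0$ such that $\Ex[Y^2|X]\le m^2$ almost surely.
\end{assM}

We may thus take $|f|\le m$ everywhere. It is shown in \cite{MVZ} that, for arbitrary designs, this assumption cannot be dropped and $m^2$ cannot be replaced by the noise variance. The letters $C$ and $c$ denote positive constants that may change from line to line; they are absolute unless stated otherwise. We set
\[
[u]_a=\max(-a,\min(u,a)),\qquad \psi(u)=[u]_1,\qquad \omega(u)=\min(u^2,1),
\]
and we will often use that $|\psi(u)-u|\le u^2/4$.

Let $(V_k)$ be a countable family of finite-dimensional linear spaces of measurable functions on $\mathcal X$. Let $\pi_k>0$ be prior weights with $\sum_k\pi_k\le1$. As is usual in model selection \cite{BBM}, the complexity of $V_k$ is
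\[
D_k=\dim V_k+\log(1/\pi_k).
\]
For a finite set $S$ of indices, put $V_S=\sum_{k\in S}V_k$ and $D_S=\sum_{k\in S}D_k$, with $V_\emptyset=\{0\}$. Then
\begin{equation}\label{kraft}
\sum_S e^{-D_S}\le\prod_k(1+\pi_k)\le e .
\end{equation}
To avoid measurability questions, fix a countable dense subset of each $V_k$ and let $\cG$ be the set of all rational linear combinations of these functions. For $g\in\cG$, define $D(g)=\min\{D_S: g\in V_S\}$. The minimum is attained because of \eqref{kraft}. We have $D(0)=0$ and
\begin{equation}\label{subadd}
D\Bigl(\frac{g+g'}2\Bigr)\le D(g)+D(g').
\end{equation}

\section{Penalized min-max estimation and an oracle inequality in deviation}\label{s3}

Let $\cH\subseteq\cG$ contain $0$ and be closed under taking midpoints. Let $T(g,g')$ be a statistic that estimates how much worse $g$ is than $g'$. Given $K\ge100$, the \emph{penalized min-max estimator} based on $T$ is the first element of $\cH$, in a fixed enumeration, at which
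\begin{equation}\label{crit}
\operatorname{crit}(g)=\sup_{g'\in\cH}\Bigl\{T(g,g')+\frac Kn\bigl(D(g)-2D(g')\bigr)\Bigr\}
\end{equation}
is within $1/n$ of its infimum. For all the statistics used below, this criterion is finite and bounded from below.

\subsection{Known bound on the second moment}

Put $\eta=10^{-8}$ and $\eps_0=1/210$; we make no attempt to optimize constants. For a scale $b>0$, define
\begin{align*}
\Psi_b(g,g')(x,y)&=\frac1\eta\,\psi\Bigl(\eta\bigl\{([g(x)/b]_7-y/b)^2-([g'(x)/b]_7-y/b)^2\bigr\}\Bigr),\\
T_b(g,g')&=P_n\Psi_b(g,g')-\eps_0P_n\,\omega\bigl((g-g')/b\bigr).
\end{align*}
Let $\hat g_b$ be the penalized min-max estimator based on $T_b$ with $\cH=\cG$, and let $\hat f_b=[\hat g_b]_b$. Here $K$ is a sufficiently large absolute constant, fixed once and for all.

\begin{theorem}\label{th1}
Let Assumption M hold. For every $\delta\in(0,1)$, with probability at least $1-\delta$,
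\begin{equation}\label{main}
\|\hat f_m-f\|^2\le\inf_k\Bigl\{\inf_{g\in V_k}\|g-f\|^2+Cm^2\,\frac{\dim V_k+\log(1/\pi_k)+\log(e/\delta)}n\Bigr\}.
\end{equation}
\end{theorem}

The estimator does not depend on $\delta$, so \eqref{main} can be integrated to give a bound in expectation. For the space of linear functions on $\RR^d$ it yields, with probability at least $1-\delta$,
\[
\Ex\bigl[(\hat f_m(X)-Y)^2\,\big|\,\hat f_m\bigr]-\inf_{w\in\RR^d}\Ex(w^\top X-Y)^2\le Cm^2\,\frac{d+\log(1/\delta)}n .
\]
The final truncation matters, since no estimator with values in the linear class has such a guarantee \cite{Sha,MVZ}.

\subsection{Choice of the scale}

When $m$ is unknown, we choose $b$ by a variant of Lepski's method \cite{Lep}. Suppose that a second independent sample $(X_l',Y_l')_{l\le n}$ is available; splitting the data changes only the constants. Put $t=\log(4/\delta)$ and $\gamma=1/1300$. For $j\in\mathbb Z$, let
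\[
b_j=16^j,\qquad h_j=\hat f_{b_j},\qquad d_j=D(\hat g_{b_j}),\qquad \tau_j=\gamma K(d_j+t)/64+t,
\]
all computed from the first sample. For $i<j$, set $\Delta=h_j-h_i$ and
\[
S_{ij}=\sum_{l=1}^n\Bigl\{\frac{\gamma}{b_j^2}\Bigl(h_i^2-h_j^2+\frac{\Delta^2}{48}\Bigr)(X_l')+\psi\Bigl(\frac{2\gamma Y_l'\Delta(X_l')}{b_j^2}\Bigr)\Bigr\}.
\]
Call $i$ \emph{accepted} if $S_{ij}\le\tau_j$ for all $j>i$. Let $\hat\jmath$ be the infimum of the integers $j$ such that every $i\ge j$ is accepted. Define $\tilde f=h_{\hat\jmath}$ if $\hat\jmath$ is finite, and $\tilde f=0$ otherwise.

\begin{theorem}\label{th2}
Fix $\delta\in(0,1)$ and let Assumption M hold for some unknown $m$. With probability at least $1-\delta$, the estimator $\tilde f$ satisfies \eqref{main}, with a larger absolute constant $C$.
\end{theorem}

\begin{remark}
No estimator satisfies \eqref{main} for all $m$ and all $\delta$ at once. The argument is in the spirit of \cite{DLLO}. Take the space of constants, a deterministic $X$, and $Y$ Bernoulli with parameter $p$, so that $m^2=p$. Let $k$ be a large constant and $n>k$. For $p=k/n$, inequality \eqref{main} with $\delta=1/4$ and Markov's inequality show that the event $\{\hat f\ge k/(2n),\ \sum_iY_i\le4k\}$ has probability at least $1/2$. Comparing likelihoods, its probability for $p=1/n$ is at least $k^{-4k}/2$. But \eqref{main} for $p=1/n$ bounds this probability by $e^{1-ck^2}$, a contradiction.
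\end{remark}

\section{Sparsity oracle inequality}\label{s4}

\subsection{Sparsity prior and SOI}

Let $\phi_1,\dots,\phi_M$ be arbitrary measurable functions and $f_\lambda=\sum_j\lambda_j\phi_j$. We use the spaces $\operatorname{span}\{\phi_j:j\in J\}$, $J\subseteq\{1,\dots,M\}$, with weights $2^{-|J|-1}\binom M{|J|}^{-1}$, similar to those of \cite{RT}. Put $H(s)=s\log(eM/s)$ and $H(0)=0$. This function increases on $[0,M]$.

\begin{corollary}\label{cor}
Let Assumption M hold and let $\hat f$ be either $\hat f_m$ or $\tilde f$. With probability at least $1-\delta$, for all $\lambda\in\RR^M$,
\begin{equation}\label{soi}
\|\hat f-f\|^2\le\|f_\lambda-f\|^2+Cm^2\,\frac{H(\|\lambda\|_0)+\log(e/\delta)}n .
\end{equation}
If $\max_j\|\phi_j\|\le L$, then on the same event the term $m^2H(\|\lambda\|_0)/n$ can be replaced by either of
\begin{equation}\label{soft}
\min_{1\le s\le M}\Bigl\{\frac{L^2\|\lambda\|_1^2}s+\frac{m^2H(s)}n\Bigr\},
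\qquad
\inf_{\tau>0}\Bigl\{\frac{m^2}n\sum_{j=1}^M\log\Bigl(1+\frac{|\lambda_j|}\tau\Bigr)+L^2\tau^2M\Bigr\}.
\end{equation}
\end{corollary}

\begin{proof}
The space indexed by $J$ has complexity at most $1+3H(|J|)$, which gives \eqref{soi}. For the rest, we average \eqref{soi} over a random vector $\lambda'$ with mean $\lambda$.

For the first bound we use Maurey's argument. Let $f_{\lambda'}$ be the average of $s$ independent functions, each equal to $\|\lambda\|_1\operatorname{sgn}(\lambda_j)\phi_j$ with probability $|\lambda_j|/\|\lambda\|_1$. Then $\|\lambda'\|_0\le s$ and $\Ex\|f_{\lambda'}-f_\lambda\|^2\le L^2\|\lambda\|_1^2/s$.

For the second, put $q=nL^2\tau^2/m^2$. If $q\ge1/e$, it suffices to use $H\le M$. Otherwise, let $p_j=\min(1,q^{1/4}|\lambda_j|/\tau)$. Independently, set $\lambda_j'=\lambda_j/p_j$ with probability $p_j$, and $\lambda_j'=0$ otherwise. Then $\Ex\|f_{\lambda'}-f_\lambda\|^2\le (m^2/n)\sum_jp_j$. We conclude from $H(s)\le s\log(1/q)+Mq$ and from
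$p_j\le p_j\log(1/q)\le4\log(1+|\lambda_j|/\tau)$, which holds by concavity of the logarithm.
\end{proof}

Under the assumptions of \cite[Proposition 1]{DT}, Assumption M holds with $m^2=\beta/2$. The second bound in \eqref{soft} therefore recovers \eqref{DT}, up to an absolute factor in the remainder, for all $\tau$ and $\lambda$ simultaneously.

\subsection{Rate optimality}

Suppose that $L\le m$. Apart from the term $m^2\log(e/\delta)/n$, Corollary~\ref{cor} gives the remainder $m^2\log(eM)/n$ for model selection aggregation and $m^2M/n$ for linear aggregation. For convex aggregation with $M>\sqrt n$ and $\Lambda=\log(eM/\sqrt n)\le n$, the choice $s=\lceil\sqrt{n/\Lambda}\rceil$ gives $m^2\sqrt{\Lambda/n}$. These are the optimal rates of \cite{Tsy03}, attained by one estimator and without the extra factor $\log(1+nM)$ of \cite{DT}. The next result, proved by standard arguments, shows that \eqref{soi} cannot be improved.

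\begin{proposition}\label{lower}
Let $1\le s\le M$ and $\delta\le1/16$. There exist a design and a dictionary of size $M$ with the following property. For every estimator $\hat f$, there is a distribution with $|Y|=m$ and $f=f_\lambda$, $\|\lambda\|_0\le s$, such that
\[
\Pb\Bigl\{\|\hat f-f\|^2\ge cm^2\min\Bigl(1,\frac{H(s)+\log(1/\delta)}n\Bigr)\Bigr\}\ge\delta .
\]
\end{proposition}

\section{Application to density estimation and classification}\label{s5}

The same construction applies to the other two models studied in \cite{DT}. With the prior of Section~\ref{s4}, both results below are SOI with the rate of \eqref{soi}.

First, let $X_1,\dots,X_n$ have a density $f\le m$ with respect to a measure $\mu$, and suppose that $V_k\subset L^2(\mu)$. The dictionary need not be bounded. Take $\cH=\cG$ and
\[
T(g,g')=\frac{\|g\|_\mu^2-\|g'\|_\mu^2-\eps_0\|g-g'\|_\mu^2}m-\frac2\eta P_n\psi\Bigl(\eta\,\frac{g-g'}m\Bigr).
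\]

\begin{proposition}\label{dens}
For a large enough absolute constant $K$, the penalized min-max estimator satisfies, with probability at least $1-\delta$,
\[
\|\hat g-f\|_\mu^2\le\inf_k\Bigl\{\inf_{g\in V_k}\|g-f\|_\mu^2+Km\,\frac{3D_k+\log(e/\delta)}n\Bigr\}.
\]
\end{proposition}

Next, let $Y\in\{-1,1\}$ and $R_\Phi(g)=\Ex\Phi(-Yg(X))$. Assume that $\Phi\ge0$ is twice continuously differentiable on $[-B,B]$, with $\Phi''\ge c_\Phi>0$ there. This covers the squared, boosting and logit losses. Let $V_k^B=\{g\in V_k:\sup|g|\le B\}$, and choose $\cG$ so that it contains a dense subset of each $V_k^B$. Take $\cH=\{g\in\cG:\sup|g|\le B\}$ and
\[
T(g,g')=P_n\{\Phi(-yg)-\Phi(-yg')\}-\frac{c_\Phi}{40}P_n(g-g')^2 .
\]

\begin{proposition}\label{class}
For a large enough $K$ depending only on $\Phi$ and $B$, the penalized min-max estimator satisfies, with probability at least $1-\delta$,
\[
R_\Phi(\hat g)\le\inf_k\Bigl\{\inf_{g\in V_k^B}R_\Phi(g)+K\,\frac{3D_k+\log(e/\delta)}n\Bigr\}.
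\]
\end{proposition}

\section{Discussion}\label{s6}

\subsection{Comparison with other methods}

Min-max estimators built on robust estimates of loss differences appear in \cite{AC,LL}. Using segments or midpoints to exploit the curvature of the loss is an idea from aggregation theory \cite{Aud,Men}. Here no separate aggregation step is needed, because of \eqref{subadd}.

The factor $\log(n/d)$ in \eqref{MVZ} comes from covering the whole class of truncated linear functions. We cover only a neighborhood, defined by $P\omega(g-g')\le r$. This set is in general neither convex nor bounded. Nevertheless, Lemma~\ref{cover} shows in effect that it splits into $e^{O(d)}$ pieces, each of which behaves like an ellipsoid outside a set of mass $O(r)$. The proof combines two known devices. One is the probability that a random sample avoids a small set, as in Clarkson and Shor \cite{CS}. The other is the exchangeability bound on leverage scores \cite{FW,Coh}.

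In expectation and for known $m$, the rate \eqref{soi} can also be reached by aggregating Forster--Warmuth estimators. The main contributions here are the bound in deviation and the adaptation to $m$. Propositions~\ref{dens} and~\ref{class} are by-products of the method; see \cite{Bel,LR} for optimal aggregation of finitely many functions under such losses. Theorem~\ref{th2} can also serve as the subroutine in \cite[Theorem 2]{TLSJ}. This removes the factor $\log(n/d)$ from their bound for responses with infinite variance.

\subsection{Computational aspects and limitations}

Our results are statistical. The criterion \eqref{crit} is not convex, and we do not know whether the bound of Theorem~\ref{th1} can be attained in polynomial time, even for a single linear space. We do not treat every loss allowed by the abstract assumptions of \cite{DT}. In particular, Proposition~\ref{class} excludes the truncated squared loss, as well as the hinge loss.

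\appendix
\section{Appendix}

\subsection{Some lemmas}

Throughout, $t\ge1$ and
\[
\sR=\sR(g,g')=\frac K{100n}\{D(g)+D(g')+t\}.
\]
The first two lemmas are deterministic.

\begin{lemma}\label{det}
Let $L:\cH\to[0,\infty)$ and $\Gamma:\cH^2\to[0,\infty)$ satisfy $\Gamma(g,(g+g')/2)\le\Gamma(g,g')$.

\emph{(i)} Suppose that, for all $g,g'\in\cH$,
\begin{equation}\label{hyp}
-\Gamma(g,g')-2\sR\le T(g,g')-L(g)+L(g')\le\sR .
\end{equation}
Then the penalized min-max estimator satisfies, with $A=5$ and for all $g'\in\cH$,
\begin{equation}\label{near}
L(\hat g)-L(g')\le\Gamma(\hat g,g')+A\,\sR(\hat g,g')+\frac Kn\{2D(g')-D(\hat g)\}.
\end{equation}

\emph{(ii)} If \eqref{near} holds for all $g'\in\cH$ with $A\le7$, then for all $g\in\cH$,
\[
\frac34\{L(\hat g)-L(g)\}+\frac12\Bigl\{L(\hat g)-L\Bigl(\frac{\hat g+g}2\Bigr)\Bigr\}\le\frac54\Gamma(\hat g,g)+\frac Kn\Bigl\{3D(g)-\frac{D(\hat g)}8+t\Bigr\}.
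\]
\end{lemma}

\begin{proof}
(i) Let $g^\dagger$ minimize $L+1.01KD/n$ up to $1/n$. The upper bound in \eqref{hyp} gives $\operatorname{crit}(g^\dagger)\le1/n+Kt/(100n)$. Hence $\operatorname{crit}(\hat g)\le2/n+Kt/(100n)\le3\sR(\hat g,g')$. Now apply the lower bound in \eqref{hyp} to $(\hat g,g')$.

(ii) The right-hand side of \eqref{near} is at most $\Gamma(\hat g,g')+(K/n)\{2.07D(g')-0.93D(\hat g)+0.07t\}$. Take $g'=g$ with weight $3/4$ and $g'=(\hat g+g)/2$ with weight $1/2$, and use \eqref{subadd}. The coefficient of $D(\hat g)$ is $2.07/2-0.93\cdot5/4<-1/8$, and that of $D(g)$ is $2.07\cdot5/4<3$.
\end{proof}

\begin{lemma}\label{point}
Let $|y|\le1$ and $\ell_a(u)=([u]_a-y)^2$. For all $a\ge16$ and $u,u'\in\RR$, with $\bar u=(u+u')/2$,
\[
\ell_1(u)-\ell_a(u')+\frac{\omega(u-u')+([u]_1-[u']_a)^2}{24}\le\frac34\{\ell_7(u)-\ell_7(u')\}+\frac12\{\ell_7(u)-\ell_7(\bar u)\}.
\]
\end{lemma}

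\begin{proof}
Let $W=\omega(u-u')+([u]_1-[u']_a)^2$. We have to show that $W/24$ is at most
\[
\Lambda=\tfrac54\ell_7(u)-\tfrac34\ell_7(u')-\tfrac12\ell_7(\bar u)-\ell_1(u)+\ell_a(u').
\]
Put $q(u)=(u-y)^2$. Then $\ell_7\le\ell_a\le q$ and $q(u)-\ell_1(u)\ge(u-[u]_1)^2$. If $|u|\le7$ and $|u'|\le a$, it follows that
\[
\Lambda\ge\tfrac14q(u)+\tfrac14q(u')-\tfrac12q(\bar u)+(u-[u]_1)^2=\tfrac18(u-u')^2+(u-[u]_1)^2,
\]
while $W\le3(u-u')^2+2(u-[u]_1)^2$.

In the remaining case we use $\ell_7\le64$, $\ell_1\le4$ and $W\le9+2\ell_a(u')$, which give
\[
\Lambda-W/24\ge\tfrac54\ell_7(u)+\tfrac16\ell_a(u')-36.375 .
\]
This is positive, since $\ell_7(u)\ge36$ if $|u|>7$ and $\ell_a(u')\ge225$ if $|u'|>a$.
\end{proof}

In the next two lemmas, $V$ is a linear space of measurable functions on a set $\mathcal Z$, of dimension at most $d$, where $d\ge1$.

\begin{lemma}\label{cover}
Let $Q$ be a finitely supported probability measure on $\mathcal Z$, let $r>0$ and $\eps\in(0,1]$. Let $v_1,\dots,v_N\in V$ satisfy $Q\omega(v_j)\le r$. Then there exist $A\subseteq\mathcal Z$ and $J\subseteq\{1,\dots,N\}$ such that
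\[
Q(A^c)\le9r,\qquad |J|\ge(\eps/1400)^dN,\qquad \|(v_i-v_j)\1_A\|_Q\le2\eps\sqrt r\quad\text{for all }i,j\in J .
\]
\end{lemma}

\begin{proof}
If $r\ge1/2$, take $A=\emptyset$. Assume $r<1/2$. Write $v_j(z)=w_j^\top x(z)$ with $x(z)\in\RR^d$, and choose $\kappa>0$ with $\kappa|w_j|^2\le d$ for all $j$. Draw $p=\lceil d/r\rceil\le2d/r$ independent points $z_1,\dots,z_p$ from $Q$, and set
\[
\Sigma=\kappa I+\sum_{i=1}^px(z_i)x(z_i)^\top,\qquad \operatorname{lev}(z)=x(z)^\top\Sigma^{-1}x(z).
\]

Fix $j$ and let $G=\{|v_j|\le1\}$, so that $Q(G^c)\le r$. The event $E$ that all $z_i$ lie in $G$ has probability at least $(1-r)^p\ge4^{-rp}\ge16^{-d}$. Given $E$, the points are i.i.d.\ with law $Q(\cdot|G)$. Hence
\[
\Ex[w_j^\top\Sigma w_j\,|\,E]\le d+pr/(1-r)\le5d .
\]
Let $z_{p+1}$ be a further independent point from $Q(\cdot|G)$, and put $\Sigma'=\Sigma+x(z_{p+1})x(z_{p+1})^\top$. Given $E$, the $p+1$ numbers $x(z_i)^\top\Sigma'^{-1}x(z_i)$ are exchangeable, and their sum is at most $d$. By the Sherman--Morrison formula, the last of them equals $\operatorname{lev}/(1+\operatorname{lev})$ evaluated at $z_{p+1}$. Since $\min(u,1)\le2u/(1+u)$ for $u\ge0$, we get
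\[
\Ex[Q\min(\operatorname{lev},1)\,|\,E]\le Q(G^c)+2d/(p+1)\le3r .
\]
By Markov's inequality, with probability at least $16^{-d}/3\ge48^{-d}$ we have both
\begin{equation}\label{good}
w_j^\top\Sigma w_j\le15d\qquad\text{and}\qquad Q\min(\operatorname{lev},1)\le9r .
\end{equation}
Averaging over $j$, we find one matrix $\Sigma$ for which \eqref{good} holds for at least $48^{-d}N$ indices $j$.

Fix this $\Sigma$ and let $A=\{\operatorname{lev}\le1\}$, so that $Q(A^c)\le9r$. The matrix $\Xi=Q(xx^\top\1_A)+(r/d)\Sigma$ satisfies $\operatorname{Tr}(\Sigma^{-1}\Xi)\le10r$. By the arithmetic--geometric mean inequality, $\det(\Sigma^{-1}\Xi)\le(10r/d)^d$.

Take a maximal $\eps\sqrt r$-separated subset of $\{w:w^\top\Sigma w\le15d\}$ for the norm $(w^\top\Xi w)^{1/2}$. The open balls of radius $\eps\sqrt r/2$ around its points are disjoint. Since $\Sigma\preceq(d/r)\Xi$, they lie in $\{w:w^\top\Sigma w\le20d\}$. Comparing volumes, their number is at most
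\[
\Bigl(\frac{80d}{\eps^2r}\Bigr)^{d/2}\det(\Sigma^{-1}\Xi)^{1/2}\le(29/\eps)^d .
\]
The closed balls of radius $\eps\sqrt r$ with the same centers cover the ellipsoid. One of them therefore contains $w_j$ for at least $(\eps/1400)^dN$ indices $j$, and these indices form $J$.
\end{proof}

We will use four standard facts. Here $\mathcal N(u,\cF,Q)$ is the covering number in $L^2(Q)$, and $Z=\sup_{F\in\cF}|(P_n-P)F|$.
\begin{itemize}
\item[(F1)] If the subgraphs of $\cF$ have VC dimension at most $q$, $q\ge1$, and $F_0$ is an envelope, then $\mathcal N(\eps\|F_0\|_Q,\cF,Q)\le(C/\eps)^{Cq}$ for $0<\eps\le1$ \cite[Theorem 2.6.7]{VW}.
\item[(F2)] Sets indexed by $q$ real parameters, and defined by a fixed Boolean formula in $k$ polynomial inequalities of degree at most $k$, form a class of VC dimension at most $2q\log_2(8ek^2)$ \cite[Theorem 2.2]{GJ}.
\item[(F3)] If $0\in\cF$, then $\Ex Z\le Cn^{-1/2}\,\Ex\int_0^\infty\sqrt{\log\mathcal N(u,\cF,P_n)}\,du$ \cite[Sections 2.2--2.3]{VW}.
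\item[(F4)] If $|F|\le1$ and $PF^2\le r$ on $\cF$, then $Z\le2\Ex Z+C\sqrt{rt/n}+Ct/n$ with probability at least $1-e^{-t}$ \cite{Bou}.
\end{itemize}

\begin{lemma}\label{dev}
Let $\cF=\{F_{\theta,v}:\theta\in\Theta,\ v\in V\}$, where $\Theta$ is a subset of a Euclidean space and $F_{\theta,v}(z)$ is continuous in $(\theta,v)$. Assume that the subgraphs of $\cF$ have VC dimension at most $C_1d$, and that pointwise
\[
F_{\theta,0}=0,\qquad |F_{\theta,v}|\le1,\qquad |F_{\theta,v}-F_{\theta,v'}|\le|v-v'| .
\]
Then for each $\alpha\in(0,1)$ there is $C=C(\alpha,C_1)$ such that, for an i.i.d.\ sample from any $P$, with probability at least $1-e^{-t}$,
\[
|(P_n-P)F_{\theta,v}|\le\alpha P\omega(v)+C\,\frac{d+t}n\qquad\text{for all }\theta,v .
\]
\end{lemma}

\begin{proof}
Constants in this proof may depend on $C_1$. Note that $F_{\theta,v}^2\le\omega(v)$.

\emph{Local entropy.} Let $Q$ be finitely supported. Suppose that $F_j=F_{\theta_j,v_j}$, $j\le N$, satisfy $Q\omega(v_j)\le r$ and are more than $8\eps\sqrt r$ apart in $L^2(Q)$. Take $A$ and $J$ from Lemma~\ref{cover}, and fix $v_0\in\{v_j:j\in J\}$. For $j\in J$, the function
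\[
F_{\theta_j,v_0}\1_A+F_j\1_{A^c}
\]
is within $2\eps\sqrt r$ of $F_j$. These functions are therefore more than $4\eps\sqrt r$ apart.

The class $\{F_{\theta,v_0}:\theta\in\Theta\}$ has the envelope $\min(|v_0|,1)$, whose norm is at most $\sqrt r$. The restriction of $\cF$ to $A^c$ has the envelope $\1_{A^c}$, whose norm is at most $3\sqrt r$. By (F1), each of the two classes is covered by $(C/\eps)^{Cd}$ balls of radius $\eps\sqrt r$. Distinct indices in $J$ correspond to distinct pairs of balls. Thus $|J|\le(C/\eps)^{Cd}$, and consequently $N\le(C/\eps)^{Cd}$ with a larger $C$.

\emph{Expectation.} Let $Z_r$ be the supremum of $|(P_n-P)F_{\theta,v}|$ over all $\theta$ and all $v$ with $P\omega(v)\le r$. Let $\hat r$ be the supremum of $P_n\omega(v)$ over the same $v$. The entropy bound for $Q=P_n$ and radius $\hat r$, together with (F3), gives
\[
\Ex Z_r\le C\sqrt{d\,\Ex\hat r/n}.
\]
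By (F2), the class $\{\omega(v)/2:v\in V\}$ also satisfies the assumptions of the lemma. Applying the last display to it yields $\Ex\hat r\le r+C\sqrt{d\,\Ex\hat r/n}$, so that $\Ex\hat r\le2r+Cd/n$. Hence $\Ex Z_r\le C(\sqrt{dr/n}+d/n)$.

\emph{Peeling.} For $l\ge0$, apply (F4) with $r_l=2^l(d+t)/n$ and with $t+l+1$ in place of $t$. With probability at least $1-e^{-t}$, for all $l$,
\[
Z_{r_l}\le C(l+2)2^{l/2}\,\frac{d+t}n\le\frac{\alpha r_l}2+C(\alpha,C_1)\frac{d+t}n .
\]
For a given $v$, use the smallest $l$ such that $P\omega(v)\le r_l$.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}

For a probability measure $Q$ on $\mathcal X$, define
\[
L_{b,Q}(g)=Q([g/b]_7-f/b)^2,\qquad \rho_{b,Q}(g,g')=Q\,\omega\bigl((g-g')/b\bigr).
\]
We abbreviate $L=L_{b,P_X}$ and $\rho=\rho_{b,P_X}(g,g')$, and write $\rho_n$ for the empirical version of $\rho$.

\begin{lemma}\label{event}
Let Assumption M hold and let $K$ be a large enough absolute constant. With probability at least $1-e^{-t}$, for all $b\ge m$ and all $g,g'\in\cG$,
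\[
|P_n\Psi_b(g,g')-L(g)+L(g')|\le\eps_0\min(\rho,\rho_n)+\sR,\qquad \rho\le2\rho_n+\sR,\qquad \rho_n\le2\rho+\sR .
\]
\end{lemma}

\begin{proof}
By rescaling, we may take $m=1$. Fix a finite set $S$ of indices. For $u,w\in V_S$ and $\beta\in(0,1]$, put $\theta=(u,\beta)$, $v(x,y)=(1+|y|)w(x)$, and
\[
F_{\theta,v}(x,y)=\psi\Bigl(\eta\bigl\{([u(x)+w(x)]_7-\beta y)^2-([u(x)]_7-\beta y)^2\bigr\}\Bigr).
\]
This equals $\eta\Psi_b(g,g')$ when $\beta=1/b$, $u=g'/b$ and $w=(g-g')/b$.

The expression in braces is $14(1+|y|)$-Lipschitz in $w(x)$, and $14\eta\le1$. Moreover, $F_{\theta,v}$ is piecewise polynomial in its $2\dim V_S+1$ parameters, with a bounded number of pieces and bounded degree. By (F2), Lemma~\ref{dev} applies with $d=\max(1,\dim V_S)$. Conditioning on $X$ gives $P\omega(v)\le4P\omega(w)$, because $\Ex[(1+|Y|)^2|X]\le4$.

Apply Lemma~\ref{dev} to this class and to $\{\omega(w)/2:w\in V_S\}$, with $t+D_S+2$ in place of $t$. By \eqref{kraft}, all these bounds hold together, for all $S$, with probability at least $1-e^{-t}$. Any pair $g,g'$ lies in some $V_S$ with $D_S\le D(g)+D(g')$. For a small absolute $\alpha$ and a large $K$, we obtain
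\[
|(P_n-P)\Psi_b(g,g')|\le\frac{\eps_0\rho}4+\frac\sR2,\qquad |\rho_n-\rho|\le\frac\rho2+\frac\sR2 .
\]

It remains to bound the bias. The expression in braces has mean $L(g)-L(g')$. It factors as $([u+w]_7-[u]_7)([u+w]_7+[u]_7-2\beta y)$, so its second moment is at most $14^2\cdot16^2\rho$. Therefore
\[
|P\Psi_b(g,g')-L(g)+L(g')|\le\frac\eta4\,14^2\,16^2\rho\le\frac{\eps_0\rho}4 .
\]
The three claims follow from the last two displays.
\end{proof}

On the event of Lemma~\ref{event}, the statistic $T_b$ satisfies \eqref{hyp} with $\Gamma=3\eps_0\rho$, for every $b\ge m$. By Lemma~\ref{det}(i),
\begin{equation}\label{pop}
L(\hat g_b)-L(g')\le3\eps_0\rho_{b,P_X}(\hat g_b,g')+5\sR(\hat g_b,g')+\frac Kn\{2D(g')-D(\hat g_b)\}.
\end{equation}
In particular, for $Q=P_X$,
\begin{equation}\label{star}
\hat g_b\text{ satisfies \eqref{near} with }L=L_{b,Q},\quad\Gamma=7\eps_0\rho_{b,Q},\quad A=7 .
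\end{equation}

Now let $Q$ be any measure for which \eqref{star} holds. Integrate Lemma~\ref{point} with respect to $Q$, taking $u=\hat g_b/b$, $u'=g/b$ and $y=f/b$. Then apply Lemma~\ref{det}(ii). The terms in $\rho_{b,Q}$ cancel, since $\frac54\cdot7\eps_0=\frac1{24}$. We get, for all $g\in\cG$ and $a\ge16$,
\begin{equation}\label{key}
\|\hat f_b-f\|_Q^2+\frac{\|\hat f_b-[g]_{ab}\|_Q^2}{24}+\frac{Kb^2D(\hat g_b)}{8n}\le\|[g]_{ab}-f\|_Q^2+\frac{Kb^2}n\{3D(g)+t\}.
\end{equation}
For $Q=P_X$, dominated convergence extends this to every $g\in V_k$, with $D_k$ in place of $D(g)$. Also, $|[g]_{ab}-f|\le|g-f|$. Taking $b=m$ and $t=\log(e/\delta)$ proves the theorem. \qed

\subsection{Proof of Theorem \ref{th2}}

Let $j^*$ be the smallest integer with $b_{j^*}\ge m$, so that $b_{j^*}<16m$. We discard four events, each of probability at most $e^{-t}=\delta/4$. The first is the failure of Lemma~\ref{event} for the first sample.

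\emph{Step 1: inequality \eqref{key} holds on the second design.} Let $Q$ be the empirical measure of $X_1',\dots,X_n'$. The pairs $(X_l',f(X_l'))$ satisfy Assumption M with the same regression function. We discard the failure of Lemma~\ref{event} for this sample.

For these responses and $b\ge m$, the truncation $\psi$ is inactive, since $64\eta\le1$. The empirical mean of $\Psi_b(g,g')$ is then $L_{b,Q}(g)-L_{b,Q}(g')$, and the lemma gives
\[
L_{b,Q}(g)-L_{b,Q}(g')\le L(g)-L(g')+\eps_0\rho_{b,Q}+\sR,\qquad \rho_{b,P_X}\le2\rho_{b,Q}+\sR .
\]
Together with \eqref{pop}, this proves \eqref{star}, and hence \eqref{key}, for this $Q$ and all $b\ge m$.

\emph{Step 2: every $i\ge j^*$ is accepted.} Let $j>i\ge j^*$ and $\zeta_l=2\gamma Y_l'\Delta(X_l')/b_j^2$. Apply \eqref{key} with $b=b_i$, $g=\hat g_{b_j}$ and $a=16^{j-i}$, so that $[g]_{ab}=h_j$. Since $(h_i-f)^2-(h_j-f)^2=h_i^2-h_j^2+2f\Delta$, we get
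\[
S_{ij}\le\frac{\gamma K(3d_j+t)}{256}+U_{ij},\qquad U_{ij}=\sum_{l=1}^n\Bigl\{\psi(\zeta_l)-\Ex[\zeta_l|X_l']-\frac{\gamma\Delta(X_l')^2}{48b_j^2}\Bigr\}.
\]
Here and in the rest of this step, we condition on the first sample and on the second design. Put $\kappa=1+j-j^*$, so that $e^\kappa\le256^{j-j^*}\le b_j^2/m^2$. For $|u|\le1$ we have $e^{\kappa u}\le1+\kappa u+e^\kappa u^2$. Hence
\[
\log\Ex e^{\kappa\psi(\zeta_l)}-\kappa\Ex\zeta_l\le\Bigl(\frac\kappa4+e^\kappa\Bigr)\Ex\zeta_l^2\le\frac{8\gamma^2\Delta(X_l')^2}{b_j^2}\le\frac{\kappa\gamma\Delta(X_l')^2}{48b_j^2}.
\]
Thus $\Ex e^{\kappa U_{ij}}\le1$ and $\Pb(U_{ij}>t)\le e^{-\kappa t}\le e^{-t}e^{-(j-j^*)}$. The sum of these probabilities over all pairs $j>i\ge j^*$ is at most $e^{-t}\sum_{k\ge1}ke^{-k}\le e^{-t}$. Outside this third event, $S_{ij}\le\tau_j$ for all such pairs, so $\hat\jmath\le j^*$.

\emph{Step 3: the procedure stops before any bad index.} We now condition on the first sample only. Write $b=b_{j^*}$ and $e_i=\|h_i-f\|^2-\|h_{j^*}-f\|^2$. Call $i<j^*$ \emph{bad} if
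\[
e_i>\frac{b^2(\tau_{j^*}+t)}{\gamma n}.
\]
Suppose that a bad index exists, and let $i$ be the largest one. It is determined by the first sample, so no union bound is needed.

Let $W$ be one summand of $S_{ij^*}$. We have $|\Delta|\le2b$ and $|h_i^2-h_{j^*}^2+\Delta^2/48|\le3b|\Delta|$. Therefore $|W|\le1+6\gamma$, and
\[
\Ex W^2\le\frac{26\gamma^2\|\Delta\|^2}{b^2},\qquad \Ex W\ge\frac\gamma{b^2}\Bigl(e_i+\frac{\|\Delta\|^2}{48}\Bigr)-\frac{\gamma^2\|\Delta\|^2}{b^2}.
\]
Since $e^{-W}\le1-W+W^2$ in this range and $27\gamma\le1/48$, it follows that $\Ex e^{-W}\le\exp(-\gamma e_i/b^2)$. By Markov's inequality, $\Pb(S_{ij^*}\le\tau_{j^*})\le e^{-t}$. Outside this fourth event, $i$ is not accepted and $\hat\jmath>i$.

We have shown that $\hat\jmath\le j^*$ and that no index in $[\hat\jmath,j^*)$ is bad. Hence
\[
\|\tilde f-f\|^2\le\|h_{j^*}-f\|^2+\frac{b^2}n\Bigl\{\frac{K(d_{j^*}+t)}{64}+\frac{2t}\gamma\Bigr\}.
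\]
This includes the case $\hat\jmath=-\infty$, because $h_i\to0$ uniformly as $i\to-\infty$. Finally, apply \eqref{key} with $Q=P_X$ and $b=b_{j^*}$. The term $Kb^2d_{j^*}/(8n)$ on its left-hand side absorbs the term in $d_{j^*}$ above. Since $b<16m$, the theorem follows. \qed

\subsection{Proof of Proposition \ref{lower}}

Take $m=1$ and $N=\lfloor M/s\rfloor$. Let $X=(U,\xi)$ be uniform on $\{1,\dots,s\}\times\{-1,1\}^N$. The dictionary consists of the functions $\1(U=l)\xi_k$, completed by zeros. For $0<a\le1/2$, consider the $(2N)^s$ functions
\[
f=a\sum_{l=1}^s\pm\,\1(U=l)\,\xi_{k_l},
\]
and let $Y\in\{-1,1\}$ have conditional mean $f$. The Kullback--Leibler divergence between any two of the resulting sample laws is at most $6na^2$. We use the standard testing bounds of \cite[Chapter 2]{Tsy09}.

Testing $f$ against $-f$ shows that, under one of them, $\|\hat f-f\|\ge a$ with probability at least $\frac14e^{-6na^2}$. This is at least $\delta$ for $a^2=c\min(1,\log(1/\delta)/n)$. It settles the case $H(s)\le C\log(1/\delta)$.

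Otherwise, $H(s)$ exceeds a large constant. The Gilbert--Varshamov bound gives $e^{cH(s)}$ of the functions that differ pairwise in at least $s/4$ blocks. Their squared distances are at least $a^2/2$. For $a^2=c\min(1,H(s)/n)$, Fano's inequality shows that $\|\hat f-f\|^2\ge a^2/8$ with probability at least $1/2$ under one of them. \qed

\subsection{Proofs of Propositions \ref{dens} and \ref{class}}

In both cases we take $t=\log(e/\delta)$ and apply Lemma~\ref{dev} on every $V_S$, with the union bound used in Lemma~\ref{event}. The VC condition follows from (F2). The resulting inequalities extend from $\cH$ to $V_k$, respectively $V_k^B$, by continuity.

\emph{Density estimation.} Let $L(g)=\|g-f\|_\mu^2/m$, $\rho=\|g-g'\|_\mu^2/m$ and $v=(g-g')/m$. Then $Pv^2\le\rho$. Lemma~\ref{dev} for $F_v=\psi(\eta v)$, together with the bias bound $|P\psi(\eta v)-\eta Pv|\le\eta^2\rho/4$, gives
\[
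|T(g,g')-L(g)+L(g')+\eps_0\rho|\le\eps_0\rho+\sR .
\]
So \eqref{hyp} holds with $\Gamma=2\eps_0\rho$. The left-hand side in Lemma~\ref{det}(ii) equals $L(\hat g)-L(g)+\rho(\hat g,g)/8$. The result follows because $\frac52\eps_0\le\frac18$.

\emph{Classification.} Let $L=R_\Phi$, $\rho=\|g-g'\|^2$ and $v=(g-g')/(2B)$. By Taylor's formula, there is a finite signed measure $\nu$ on $[-B,B]$ such that $\Phi(u)=\Phi(-B)+\int(u-a)_+\,\nu(da)$ for $|u|\le B$. Apply Lemma~\ref{dev} to $\omega(v)/2$ and to
\[
F_{(g',a),v}=\psi\Bigl(\frac{(-y(g'+2Bv)-a)_+-(-yg'-a)_+}{2B}\Bigr).
\]
For $g,g'\in\cH$, the truncation $\psi$ is inactive and $\omega(v)=v^2$. Integrating over $a$, and choosing $\alpha$ small and $K$ large in terms of $\Phi$ and $B$, we get
\[
\Bigl|T(g,g')-L(g)+L(g')+\frac{c_\Phi\rho}{40}\Bigr|\le\frac{c_\Phi\rho}{40}+\sR .
\]
So \eqref{hyp} holds with $\Gamma=c_\Phi\rho/20$. By strong convexity, the left-hand side in Lemma~\ref{det}(ii) is at least $L(\hat g)-L(g)+c_\Phi\rho(\hat g,g)/16$. The last term equals $\frac54\Gamma(\hat g,g)$, which completes the proof. \qed

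\end{document}
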